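\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notations}[theorem]{Notations}
\newtheorem*{assumptionA}{Assumption (A)}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\E{\mathbb E}\def\bP{\mathbb P}
\def\La{\Lambda}\def\eps{\varepsilon}\def\dd{\mathrm d}
\def\Circ{\operatorname{Circ}}\def\Var{\operatorname{Var}}
\def\sO{\mathsf O}\def\sC{\mathsf C}

\begin{document}

\title[Potts models with correlated couplings]{On the Weinrib--Halperin exponent of planar Ising and Potts models with correlated random couplings}
\author{Claude}
\date{Autonomous unpublished manuscript}

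\begin{abstract}
We consider the random-cluster model on $\Z^2$, with any $q\ge1$, in a self-dual Gaussian environment with covariance proportional to $|x|^{-a}$. For all sufficiently small $a>0$ we prove that the correlation length at distance $t$ from criticality is of order $|t|^{-2/a}$. We also obtain crossing estimates that are uniform in the boundary conditions, and power laws at the critical point. This confirms the Weinrib--Halperin prediction $\nu=2/a$, in the regime of strong correlations, for the Ising model and for all Potts models, including those whose transition is of first order without disorder.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper is about two-dimensional ferromagnets whose couplings are quenched random variables with correlations decaying like $|x|^{-a}$. We show that, when $a$ is small, the correlation length exponent equals $2/a$ whatever the number of spin states. This is the value predicted by Weinrib and Halperin \cite{WH83}.

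\subsection{The model}
Write $\La_r(z)=z+[-r,r]^2$ and $\La_r=\La_r(0)$. When we evaluate a function at an edge of $\Z^2$, or say that an edge lies in a set, we refer to its midpoint. Fix $q\ge1$. Given a finite domain $\La$ and real numbers $u=(u_e)$, the \emph{random-cluster measures} on configurations of the edges of $\La$ are
\[
\phi^\bullet_{\La,u}(\omega)\ \propto\ q^{k^\bullet(\omega)}\prod_{e}\big(\sqrt q\,e^{u_e}\big)^{\omega_e},\qquad \bullet\in\{0,1\}.
\]
Here $k^\bullet$ counts clusters when all edges outside $\La$ are closed ($\bullet=0$, \emph{free}) or open ($\bullet=1$, \emph{wired}). The infinite-volume limits are denoted by $\phi_u^0$ and $\phi_u^1$. For integer $q\ge2$ these measures represent the Potts ferromagnet with couplings $\log(1+\sqrt q\,e^{u_e})$, which is the Ising model if $q=2$. The probability $\phi^0_u(0\leftrightarrow x)$ is then its normalized two-point function, and $\phi^1_u(0\leftrightarrow\infty)$ is its spontaneous magnetization. See \cite{Gri06} for background.

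We now define the environment. Fix once and for all a smooth radial function $g\ge0$, supported in the disc of radius $1/4$, with $\int g^2=1$. Let $W$ be white noise on $\R^2\times[1,\infty)$. For $\sigma>0$ and $a\in(0,1)$ put
\begin{equation}\label{e:X}
X(x)=\sigma\int_1^\infty\!\!\int_{\R^2}s^{-(3+a)/2}\,g\Big(\frac{x-y}{s}\Big)\,W(\dd y,\dd s).
\end{equation}
A change of variables gives, for distinct edges $e$ and $f$,
\[
\Var X(e)=\frac{\sigma^2}{a},\qquad \E[X(e)X(f)]=\frac{\sigma^2\kappa_a}{|e-f|^{a}},\qquad \kappa_a=\int_0^\infty v^{a-1}(g*g)(v,0)\,\dd v .
\]
We take $u=t+X$ with $t\in\R$. Thus $X$ describes a random local critical temperature, and $t$ plays the role of $T_c-T$. The law of the environment is self-dual at $t=0$.

\subsection{Correlated disorder and the Weinrib--Halperin prediction}

The average of $X$ over a box of side $N$ is of order $N^{-a/2}$, so such a box cannot resolve smaller values of $t$. Extending the criterion of Harris \cite{Har74}, Weinrib and Halperin \cite{WH83} argued that for small enough $a$ this is the only obstruction, so that the correlation length behaves like $|t|^{-\nu}$ with $\nu=2/a$. For the planar Ising model the prediction covers all $a<2$. It is supported by renormalization group computations \cite{RS08,DFBH16}. For planar Potts models, see \cite{Cha14,CPS23,RCP26} for expansions and simulations. These works also indicate that the relation may fail for non-Gaussian disorder.

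The rigorous results are mostly one-sided. Chayes, Chayes, Fisher and Spencer \cite{CCFS86} proved $\nu\ge2/d$ for independent disorder. For level sets of planar Gaussian fields, where the same value $2/a$ is expected \cite{Wei84}, Muirhead and Severo \cite{MS24} proved $\nu\ge2/a$ for Cauchy covariances with $a\le1$, and found the decay of subcritical connections at a fixed level. The equality is known for level sets of the Gaussian free field on certain transient cable graphs \cite{DPR23}, thanks to exact identities special to that model. We know of no earlier proof of $\nu=2/a$ for an Ising or Potts model with isotropic correlated couplings.

For $q>1$ there is a difficulty that percolation does not have: boundary conditions may select different phases. Without disorder this happens exactly when $q>4$ \cite{DST17,DGHMT21}. Independent disorder removes the coexistence in infinite volume \cite{AW90,CS99}, but this gives no estimates that are uniform over scales. For $1<q\le4$, crossing estimates were obtained in \cite{AM25} when the strength of the disorder vanishes as the box grows. For $q>4$, the recent work \cite{SS26} determines the scale at which the rounding sets in, and notes that a crossing bound valid at all larger scales is open.

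\subsection{Main results}

Let $p^\bullet_N(t)$ be the expectation of the $\phi^\bullet_{\La_{4N},t+X}$-probability that $[-2N,2N]\times[-N,N]$ has an open crossing from left to right.

\begin{theorem}\label{thm1}
For every $q\ge1$ and $\sigma>0$ there is $a_0>0$ with the following property. For each $a\in(0,a_0)$ there are $c,C>0$ such that, for all $N\ge1$, $t\in[0,1]$ and $\bullet\in\{0,1\}$,
\[
c\,e^{-Ct^2N^a}\le p_N^\bullet(-t)\le C\,e^{-ct^2N^a},\qquad
c\,e^{-Ct^2N^a}\le 1-p_N^\bullet(t)\le C\,e^{-ct^2N^a}.
\]
Consequently, for every sufficiently small $\eps_0>0$, the correlation lengths
\[
\xi_-(t)=\min\{N:p^\bullet_N(-t)\le\eps_0\},\qquad \xi_+(t)=\min\{N:p^\bullet_N(t)\ge1-\eps_0\}
\]
satisfy $\xi_\pm(t)\asymp t^{-2/a}$ as $t\downarrow0$. That is, $\nu=2/a$ on both sides of the transition.
\end{theorem}

The same length governs the averaged spin correlations.

\begin{theorem}\label{thm2}
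Let $q,\sigma,a$ be as in Theorem \ref{thm1}. There are $c,C>0$ such that, for all $x\ne0$, $t\in[0,1]$ and $\bullet\in\{0,1\}$,
\begin{gather*}
c\,|x|^{-C}e^{-Ct^2|x|^a}\le\E\,\phi^\bullet_{-t+X}(0\leftrightarrow x)\le C\,|x|^{-c}e^{-ct^2|x|^a},\\
c\,t^{C}\le\E\,\phi^\bullet_{t+X}(0\leftrightarrow\infty)\le C\,t^{c}.
\end{gather*}
In particular, for every $q$ the transition occurs at $t=0$ and is continuous, and critical correlations decay polynomially.
\end{theorem}

\begin{remark}
At $t=0$, Theorem \ref{thm1} is a Russo--Seymour--Welsh estimate at all scales. By monotonicity it holds for arbitrary boundary conditions. Averaged correlations decay more slowly than exponentially, so $\xi$ cannot be defined by an exponential rate. We use a finite-size definition, as in \cite{CCFS86,MS24}.
\end{remark}

\begin{remark}
The constant $a_0$ depends only on an upper bound for $(1+\log q)/\sigma$. Our value is very small and we do not try to optimize it. The prediction in the rest of its expected range, for instance $a$ close to $2$ in the Ising model, is not settled here.
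\end{remark}

Let us describe the two new steps. We show by induction that the critical window at scale $2^n$, boundary effects included, is at most a large constant $M$ times the strength of the environment at that scale. Firstly, this bound at smaller scales implies that crossing thresholds fluctuate by only $o(M)$, for any boundary conditions. Here we combine Talagrand's inequality \cite{Tal94} with the averaging trick of \cite{BKS03} and a local modification in the spirit of \cite{AG91}. Thresholds of Gaussian fields were studied by hypercontractivity in \cite{MRV23}. Secondly, if the induction failed, two phases would coexist over many scales. We exclude this by comparing bulk and surface free energies, following the idea of Imry and Ma \cite{IM75} as developed in \cite{AW90,AP19}. We have no useful bound on the surface tension, so we express both sides of the comparison through one unknown local cost, which then cancels.

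\begin{notations}
Diameters and distances refer to the supremum norm. In Sections \ref{sec:pre}--\ref{sec:good} the constants $c,C$ are absolute, and $o(1)$ tends to zero as $M\to\infty$, uniformly in all other parameters. In Section \ref{sec:main} constants may depend on $q,\sigma,a$ and $M$.
\end{notations}

Section \ref{sec:pre} contains preliminaries and states the key estimate, Theorem \ref{thm:good}. The two steps above occupy Sections \ref{sec:sharp} and \ref{sec:good}. Theorems \ref{thm1} and \ref{thm2} are deduced in Section \ref{sec:main}. A variance inequality is proved in Appendix \ref{app}.

\section{Preliminaries on the environment and on crossings}\label{sec:pre}

\subsection{The Gaussian field}
For $k\ge1$, let the \emph{layer} $X_k$ be the part of \eqref{e:X} with $s\in[2^{k-1},2^k)$, and put $\sigma_k=\sigma2^{-ak/2}$. We write $X_{(k,n]}$, $X_{\le n}$ and $X_{>k}$ for the corresponding sums of layers. The layers are independent and symmetric in law. They are invariant under the symmetries of the plane and have nonnegative covariances. The value $X_k(x)$ uses only the noise in $\La_{2^{k-2}}(x)$, and its variance is comparable to $\sigma_k^2$.

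The law of the smooth field $\sigma_k^{-1}X_k(2^k\,\cdot)$ does not depend on $k$. Hence, if $1\le\sigma_i\le2$ for $k<i\le n$, the Borell--TIS inequality and a union bound give, for $D\ge1$ and $x>0$,
\begin{align}
\bP\Big(\sup_{\La_{D2^k}}|X_{(k,n]}|>x\Big)&\le CD^2e^{-cx^2/(n-k)},\label{e:sup}\\
\bP\Big(\sup_{\La_{D2^k}}|\nabla X_{(k,n]}|>2^{-k}x\Big)&\le CD^2e^{-cx^2}.\label{e:grad}
\end{align}
Adding to $W$ a suitable constant density on $\La_{3\cdot2^{k-1}}(z)\times[2^{k-1},2^k)$ adds a \emph{bump} to $X_k$. This is a function with values in $[0,C\sigma_k]$, at least $\sigma_k$ on $\La_{2^k}(z)$ and zero outside $\La_{2^{k+1}}(z)$. The Cameron--Martin norm of this shift is at most $C$.

\subsection{Random-cluster measures}
We encode boundary conditions by allowing $u_e=+\infty$ or $-\infty$, and then call $e$ \emph{frozen} open or closed. Outside a finite set all edges are frozen in the same state. We write $\phi_u$ for the resulting measure, and $\phi^{0,H}_{\La,u}$ for the free measure with the edges of $H$ frozen open. We use without comment the FKG inequality, the domain Markov property and monotonicity in $u$ \cite{Gri06}. The dual of $\phi_u$ is $\phi_{-u}$ on the dual lattice. Since $-X$ has the law of $X$, each statement below has a dual version. Duality shifts the centres of boxes by $(\frac12,\frac12)$. This is negligible at the scales we use, and we suppress it.

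We need all these measures on one probability space. Give each edge two independent rate-one Poisson processes on $(-\infty,0]$, of opening and of closing attempts, with independent standard logistic marks $\zeta$. Let $\chi=1$ if the endpoints of $e$ are connected without using $e$, and $\chi=-1$ otherwise. An opening attempt opens $e$ if $u_e+\zeta+\frac\chi2\log q\ge0$. A closing attempt closes $e$ if this quantity is negative. These maps are monotone and the dynamics is reversible for $\phi_u$. Coupling from the past \cite{PW96} gives configurations $\omega(u)$ with law $\phi_u$, for all $u$ simultaneously. We write $\omega^\bullet_\La(u)$ for the one with law $\phi^\bullet_{\La,u}$.

The configuration $\omega(u)$ uses only the attempts on unfrozen edges. It is increasing in $u$ and in the set of opening attempts, and decreasing in the set of closing attempts. By the Harris--FKG inequality and Pitt's theorem \cite{Pit82}, any process that is monotone in this way in $X$ and in the attempts is positively associated. From now on $\bP$ and $\E$ also refer to the attempts.

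Let $\Circ(z;r,r')$ be the event that $\La_{r'}(z)\setminus\La_r(z)$ contains an open circuit surrounding $\La_r(z)$, and let $\Circ^*(z;r,r')$ be its dual version. We omit $z$ if $z=0$. Conditioning on the outermost circuit shows that, for increasing $E$ depending on the edges of $\La_r(z)$,
\begin{equation}\label{e:chain}
\phi_u\big(E\mid\Circ(z;r,r')\big)\ge\phi^1_{\La_{r'}(z),u}(E),\qquad
\phi_u\big(E\mid\Circ^*(z;r,r')\big)\le\phi^0_{\La_{r'}(z),u}(E).
\end{equation}

The event $\Circ(r,r')$ fails exactly when some curve crosses the annulus and avoids all open edges. Call a circuit \emph{small} if its diameter is less than $\min(r,r'-r)$. We record two consequences.
\begin{itemize}
\item \emph{Gluing.} If the annulus contains a closed curve around $\La_r$ each of whose points is surrounded by a small open circuit, then $\Circ(r,r')$ occurs. The same principle gives crossings of rectangles.
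\item \emph{Insensitivity.} The event $\Circ(r,r')$ is unaffected by opening all edges inside a small open circuit, or by closing all edges inside a small dual circuit.
\end{itemize}

\begin{lemma}\label{lem:fill}
Let $H$ be bounded, and let $S$ be the event that each face meeting $H$ is surrounded by an open circuit of diameter at most $r$. Let $F$ be an increasing function that is unaffected by opening all edges inside such a circuit. Then $\phi_u(F\mid S)\ge\phi_{u^H}(F)$, where $u^H$ is $u$ with the edges of $H$ frozen open.
\end{lemma}

\begin{proof}
Reveal the dual clusters of the faces meeting $H$. The event $S$ says that their outer boundaries, which are open circuits, have diameter at most $r$. Now open all edges inside these circuits, which does not change $F$. The conditional law of the resulting configuration is $\phi_v$, where $v$ is $u$ with the edges on and inside the circuits frozen open. Finally $v\ge u^H$.
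\end{proof}

\subsection{Crossings and good scales}
K\"ohler-Schindler and Tassion \cite[Theorem 1]{KST23} proved the following. For each aspect ratio there is a homeomorphism $\psi$ of $[0,1]$ such that, for any positively associated bond percolation invariant under the symmetries of $\Z^2$, a rectangle with short-way crossing probability $p$ has long-way crossing probability at least $\psi(p)$. A union bound over small rectangles and the usual FKG construction give the form that we use.

\medskip\noindent\textbf{(RSW)} \emph{For such a percolation, suppose that $\La_{3L}$ contains an open path of diameter at least $L/10$ with probability at least $p$. If $1\le\alpha<\beta\le2$ and $L\ge L_0(\alpha,\beta)$, then $\Circ(\alpha L,\beta L)$ has probability at least $c(p,\alpha,\beta)>0$.}

\medskip\noindent By self-duality, the hypothesis holds with an absolute $p$ for the percolation $\{e:Y(e)\ge0\}$, where $Y$ is any sum of layers.

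Counting paths, we fix an absolute constant $\delta>0$ with the following property.

\medskip\noindent\textbf{(P)} \emph{Suppose that the sites of $\Z^2$ are declared favourable in a $40$-dependent way, each with probability at least $1-\delta$. Then a given site starts a $*$-path of unfavourable sites of diameter at least $D\ge1$ with probability at most $e^{-10D}$. In particular, for $D\ge200$ there is a circuit of favourable sites around the origin in $\La_{1.6D}\setminus\La_{1.4D}$, except with probability $e^{-D}$.}

\medskip
Let $M$ be a large integer, and set
\[
J_1=\lceil M^{4/3}\rceil,\qquad J=\lceil M^{3/2}\rceil,\qquad K=2^{J_1},\qquad b=\lceil3\log_2M\rceil,\qquad \eps=M^{-10}.
\]

\begin{definition}
The scale $n$ is \emph{good} if, with $L=2^n$,
\[
\E\,\phi^0_{\La_{16L},\,M\sigma_n+X_{\le n}}\big(\Circ(L,2L)\big)\ge1-\delta .
\]
\end{definition}

\begin{theorem}\label{thm:good}
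There is an absolute constant $M_0$ with the following property. If $M\ge M_0\big(1+\frac{1+\log q}{\sigma}\big)$ and $a\le\frac1{3MK}$, then any $3J$ consecutive integers in $[K,\infty)$ include a good scale.
\end{theorem}

From now on $M$ and $a$ satisfy these conditions.

\section{Sharp thresholds}\label{sec:sharp}

Throughout this section we work under the following induction hypothesis.

\begin{assumptionA}
The integer $m$ exceeds $4K$, and any $3J+1$ consecutive integers in $[K,m]$ include a good scale.
\end{assumptionA}

We measure fields in units of $\sigma_m$. That is, we replace $X$ by $X/\sigma_m$, and read $\phi_u$ and $\omega(u)$ as $\phi_{\sigma_mu}$ and $\omega(\sigma_mu)$. By the choice of $a$, we then have $1\le\sigma_k\le1+1/M$ for $m-3K\le k\le m$. So \eqref{e:sup} and \eqref{e:grad} apply to these layers.

Let $h=h_{k,z}$ be the average of the bumps centred at $z$ in the layers $k+1,\dots,k+M$. Then $0\le h\le C$, $h\ge1$ on $\La_{2^{k+1}}(z)$, and $h=0$ outside $\La_{2^{k+M+1}}(z)$. Its Cameron--Martin norm is at most $CM^{-1/2}$. Let $Z=Z_{k,z}$ be the standard Gaussian coordinate of $W$ in this direction. The Cameron--Martin formula gives, for $F\ge0$ and $|s|\le8M$,
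\begin{equation}\label{e:CM}
\E\big[F(X+sh)\,\mathbf 1_{|Z|\le4\sqrt J}\big]\le e^{CM+C\sqrt{MJ}}\,\E F(X)\le\Gamma\,\E F(X),\qquad\Gamma:=e^{CM^{5/4}}.
\end{equation}
We allow $\Gamma$ to absorb factors of size $e^{CM}$ from line to line.

\subsection{Forcing a circuit}

\begin{lemma}\label{lem:force}
Let $m-2K\le k\le m$ and $\rho=2^k$. Then
\[
\E\,\phi^0_{\La_{2\rho}\setminus\La_\rho,\,3M+X_{\le k}}\big(\Circ(\rho,2\rho)\big)\ge1-e^{-M^{1.9}}.
\]
\end{lemma}

\begin{proof}
\textbf{Step (1):} Say that $(i,t)$ is \emph{admissible} if the inequality defining a good scale $i$ holds with $t$ in place of $M\sigma_i$. In that case, with $r=2^{i+b}$,
\begin{equation}\label{e:boost}
\E\,\phi^0_{\La_{2r}\setminus\La_r,\,t+M/4+X_{\le i+b}}\big(\Circ(r,2r)\big)\ge1-e^{-M^{1.9}}.
\end{equation}
Indeed, call $y\in2^i\Z^2$ favourable if $\omega^0_{\La_{16\cdot2^i}(y)}(t+X_{\le i})\in\Circ(y;2^i,2^{i+1})$. By (P), there is a circuit of favourable sites in the middle of the annulus, except with probability $e^{-M^3}$. By \eqref{e:sup}, $|X_{(i,i+b]}|\le M/4$ on $\La_{2r}$, except with probability $C4^be^{-cM^2/b}$. Monotonicity and gluing give \eqref{e:boost}.

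\textbf{Step (2):} Choose a good scale $i\in[k-4J,k-J]$, so that $(i,M+1)$ is admissible. Put $k_1=i+b$, $k_2=k-b$ and $Y=X_{(k_1,k_2]}$. Each of the following has probability $1-o(1)$.
\begin{itemize}
\item For every $y\in2^{k_1}\Z^2\cap\La_{2^{k_2+1}}$, the free configuration in $\La_{2^{k_1+1}}(y)$ with field $3M/2+X_{\le k_1}$ lies in $\Circ(y;2^{k_1},2^{k_1+1})$. This follows from \eqref{e:boost}, as there are at most $C4^{4J}$ such sites.
\item The oscillation of $Y$ on each $\La_{2^{k_1+2}}(y)$, for $y$ as above, is at most $M/4$. This follows from \eqref{e:grad}.
\item There is a circuit around the origin in $\La_{1.6\cdot2^{k_2}}\setminus\La_{1.4\cdot2^{k_2}}$ on which $Y\ge-M/4$. Indeed, the maximum over such circuits of $\min Y$ is nonnegative with probability at least $c$, by (RSW). It is a $C\sqrt J$-Lipschitz function of $W$, so Gaussian concentration applies.
\end{itemize}
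Gluing along this circuit shows that $(k_2,2M)$ is admissible. Now apply Step (1) again.
\end{proof}

\subsection{Pivotal boxes}
Fix $n\in(m-3J,m]$ and put $L=2^n$. A \emph{frame} is a pair $(\sO,\sC)$ of disjoint subsets of the plane, one of which is bounded while the other contains $\La_{20L}^c$. Let $\omega_t^{\sO,\sC}$ be the configuration with field $t+X_{\le n}$, frozen open on $\sO$ and closed on $\sC$.

Consider a frame and an event $A=\Circ(x;\alpha L,\beta L)$ with $\alpha\ge1$ and $\beta\ge\alpha+1/3$. Their \emph{threshold} is
\[
\tau=\inf\{t\in[-3M,3M]:\omega_t^{\sO,\sC}\in A\},\qquad\inf\emptyset=3M .
\]
It is a decreasing function of the field, and is $1$-Lipschitz in the supremum norm. The field has a density on any finite set of edges. So $\mu(e)=-\partial\tau/\partial X(e)$ exists almost surely, and defines a random measure of mass at most one.

Let $u=t+X_{\le n}$, frozen according to the frame. Let $u^+$ and $u^-$ be obtained by freezing all of $\La_{2^k}(z)$ open and closed, respectively, and let $\tau^\pm$ be the corresponding thresholds. Define
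\[
I_k(z,t)=\phi_{u^+}(A)-\phi_{u^-}(A),\qquad
\iota_k(z)=\E[\tau^--\tau^+]=\int_{-3M}^{3M}\E I_k(z,t)\,\dd t\le6M .
\]

\begin{lemma}\label{lem:piv}
Let $n-K\le k\le n-J_1$, and suppose that the frame freezes no edge of $\La_{2^{k+1}}(z)$. Then
\[
\iota_k(z)\le\Gamma\,\E\mu\big(\La_{2^{k+M+1}}(z)\big)+100^{-J}\iota_{k+J}(z)+e^{-10K}.
\]
\end{lemma}

\begin{proof}
Put $\rho=2^k$, $I=I_k(z,t)$ and $I'=I_{k+J}(z,t)$, so that $I\le I'$. Let $1-\eps^+$ be the quenched probability appearing in Lemma \ref{lem:force}, centred at $z$. Let $1-\eps^-$ be its dual version, with field $-3M+X_{\le k}$.

Suppose that $v=u$ outside $\La_{2^{k+J}}(z)$, that $v\ge u$ outside $\La_\rho(z)$, and that $v\ge3M+X_{\le k}$ on the annulus $\La_{2\rho}(z)\setminus\La_\rho(z)$. We claim that
\begin{equation}\label{e:screen}
\phi_v(A)\ge\phi_{u^+}(A)-\eps^+I'.
\end{equation}
Take $H=\La_\rho(z)$ and $r=4\rho$ in Lemma \ref{lem:fill}. Then $\phi_v(S)\ge1-\eps^+$, and $\phi_v(A\mid S)\ge\phi_{u^+}(A)$ by insensitivity. The event $S$ depends only on the edges of $\La_{2^{k+J}}(z)$, so $\phi_v(A\mid S^c)\ge\phi_{u^+}(A)-I'$. This proves \eqref{e:screen}. The dual statement bounds $\phi_v(A)$ from above by $\phi_{u^-}(A)+\eps^-I'$.

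Assume that the oscillation of $X_{(k,n]}$ on $\La_{2\rho}(z)$ is at most $M$. Let $y=t+X_{(k,n]}(z)$ and $h=h_{k,z}$. If $y\ge4M$, use \eqref{e:screen} with $v=u^-$. If $y\le-4M$, use its dual with $v=u^+$. Otherwise use both, with $v=u\pm8Mh$. In each case
\begin{equation}\label{e:piv}
I\le\phi_{u+8Mh}(A)-\phi_{u-8Mh}(A)+(\eps^++\eps^-)I'.
\end{equation}

Let $k'=\min(k+J-2,n)$. Let $B_1$ be the event that $|Z_{k,z}|>4\sqrt J$ or that $X_{(k,k']}$ oscillates by more than $M/2$ on $\La_{2\rho}(z)$. Let $B_2$ be the event that $X_{(k',n]}$ does so. By \eqref{e:grad} and Lemma \ref{lem:force},
\[
\E[\mathbf 1_{B_1}+\eps^++\eps^-]\le100^{-J},\qquad\bP(B_2)\le Ce^{-c4^J}.
\]
The part of the noise that determines $B_1$ and $\eps^\pm$ affects the field only inside $\La_{2^{k+J}}(z)$. Hence $(\mathbf 1_{B_1},\eps^\pm)$ is independent of $I'$.

Bound $I$ by $I'$ on $B_1$, by $1$ on $B_2$, and by \eqref{e:piv} elsewhere. Then take expectations and integrate over $t$. The first difference in \eqref{e:piv} contributes at most
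\[
\E\Big[\big(\tau(X-8Mh)-\tau(X+8Mh)\big)\mathbf 1_{|Z|\le4\sqrt J}\Big]
=\int_{-8M}^{8M}\E\Big[\sum_eh(e)\,\mu_{X+sh}(e)\,\mathbf 1_{|Z|\le4\sqrt J}\Big]\dd s .
\]
We conclude by \eqref{e:CM}.
\end{proof}

\subsection{Concentration of thresholds}
Write $D^r$ for the $r$-neighbourhood of a set $D$.

\begin{proposition}\label{prop:sharp}
Assume \textup{(A)}. Let $n\in(m-3J,m]$, $L=2^n$, $|t|\le2M$ and $2^{-J_1-1}L\le w\le L/10$. Let $(\sO,\sC)$ be a frame with $\sO^w\cap\sC^w=\emptyset$. Then
\[
\bP\big(\omega_t^{\sO,\sC^w}\in\Circ(1.4L,1.6L)\big)\ge\frac1M
\quad\Longrightarrow\quad
\bP\big(\omega_{t+M/100}^{\sO^w,\sC}\in\Circ(1.2L,1.8L)\big)\ge1-\eps .
\]
\end{proposition}

\begin{proof}
\textbf{Step (1): averaging.} Let $k=n-K$. Let $\theta=(x,r_1,r_2)$, with $x$ uniform in $2^k\Z^2\cap\La_{w/3}$ and $r_1,r_2$ uniform in $[w/3,2w/3]$. Let $\tau_\theta$ be the threshold of $\Circ(x;1.3L,1.7L)$ in the frame $(\sO^{r_1}+x,\sC^{r_2}+x)$, and let $\bar\tau$ be its average over $\theta$. Each of these frames and events lies between the two in the statement. Hence $\bP(\bar\tau\le t)\ge1/M$, and it suffices to prove that $\bP(\bar\tau\ge t+M/100)\le\eps$.

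We split the randomness into independent pieces. For $z\in2^k\Z^2$, the \emph{fine variable} $y_z$ consists of the attempts and of the noise in layers at most $k$, over the square of side $2^k$ centred at $z$. It affects only edges of $\La_{2^k}(z)$. Each layer $j\in(k,n]$ is split into \emph{blocks} $Q$, which are squares of side $2^j$. Only a finite-dimensional projection of the noise in a block matters.

\textbf{Step (2): the boundary.} Put $w'=2^{-K/2}L$. Call $z$ \emph{interior} for $\theta$ if it is at distance more than $w'/2$ from the frozen sets. Let $\tilde\tau_\theta$ be obtained from $\tau_\theta$ by integrating out the fine variables that are not interior. Let $\tilde\tau$ be its average over $\theta$.

The threshold $\tau'_\theta$, defined with $r_1+w'$ and $r_2+w'$, does not depend on those variables. So $\E|\tau_\theta-\tilde\tau_\theta|\le2\E|\tau_\theta-\tau'_\theta|$. The threshold is monotone in each of $r_1$ and $r_2$, and has range $6M$. The average of $|\tau_\theta-\tau'_\theta|$ over $r_1,r_2$ is therefore at most $CMw'/w$. Thus
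\begin{equation}\label{e:bdry}
\E|\bar\tau-\tilde\tau|\le e^{-M}.
\end{equation}

\textbf{Step (3): fine variables.} For an interior $z$, iterate Lemma \ref{lem:piv} along the scales $k+lJ$, $0\le l<\lfloor K/2J\rfloor$. We have
\[
\sum_{z\in2^k\Z^2}\mu\big(\La_{2^{k+lJ+M+1}}(z)\big)\le C4^{lJ+M},
\]
and there are at most $C4^K$ interior points. Hence, for each $\theta$,
\begin{equation}\label{e:sumpiv}
\sum_{z\text{ interior}}\iota_k(z)\le C\Gamma\,4^M\sum_{l\ge0}25^{-lJ}+C4^K\big(e^{-10K}+M\,100^{J}\,10^{-K}\big)\le\Gamma .
\end{equation}
The thresholds $\tau_\theta^\pm$ for $\La_{2^k}(z)$ do not depend on $y_z$, and $\tau_\theta^+\le\tau_\theta\le\tau_\theta^-$. So $\tilde\tau$ lies between two variables not depending on $y_z$. Their expected difference $o_z$ is at most the average over $\theta$ of $\iota_k(z)\mathbf 1_{z\text{ interior}}$. By \eqref{e:sumpiv}, translation invariance and the average over $x$,
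\begin{equation}\label{e:fine}
\sum_zo_z\le\Gamma,\qquad\max_zo_z\le C4^{J_1-K}\Gamma .
\end{equation}

\textbf{Step (4): blocks.} Let $\tilde\mu=-\partial\tilde\tau/\partial X$, again a measure of mass at most one. If $Q$ is a block and $Q^+$ is the concentric square of twice the side, then $|\nabla_Q\tilde\tau|\le C\tilde\mu(Q^+)$. For a block in layer $n-i$, the average over $x$ gives $\E\tilde\mu(Q^+)\le C4^{J_1-i}$.

Let $\psi:\R\to[0,1]$ be $1$-Lipschitz, and put $\kappa=\E\psi'(\tilde\tau)^2$. Apply Lemma \ref{lem:tal} to $\psi(\tilde\tau)$, with one group for each layer. For layer $n-i$ we have
\[
S_1\le S_2\le C\kappa,\qquad S_1\le C4^{J_1-i}.
\]
Take $T=0$ if $i\le10J_1$, and $T=i$ otherwise. For the fine variables take $T=K$ and use \eqref{e:fine}. Since $\log K\le J_1$ and $M^{5/4}=o(J_1)$, we get
\begin{equation}\label{e:var}
\Var\psi(\tilde\tau)\le C(J_1+\log K)\kappa+Ce^{-J_1}+C\Gamma/K\le\Delta^2\kappa+e^{-M},\qquad\Delta:=CM^{2/3}.
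\end{equation}

\textbf{Step (5): the tail.} We iterate \eqref{e:var}, in the spirit of \cite{BR08}. Put $s_i=t+1+i\Delta$ and $\pi_i=\bP(\tilde\tau>s_i)$. By \eqref{e:bdry}, $1-\pi_0\ge1/(2M)$. Let $\psi$ increase linearly from $0$ to $1$ on $[s_i,s_{i+1}]$. Then
\[
(1-\pi_i)\pi_{i+1}\le\Var\psi(\tilde\tau)\le\pi_i-\pi_{i+1}+e^{-M}.
\]
It follows that the odds $\pi_i/(1-\pi_i)$ are multiplied at each step by at most $2/3$, up to an additive error $CMe^{-M}$. So $\pi_i\le\eps/2$ for some $i\le C\log M$. As $\Delta\log M=o(M)$, a last use of \eqref{e:bdry} completes the proof.
\end{proof}

\section{Existence of good scales}\label{sec:good}

\subsection{The initial scales}
In this subsection only, we return to the original units.

\begin{lemma}\label{lem:base}
Every scale $n\in[K,4K]$ is good.
\end{lemma}

\begin{proof}
Let $\zeta_e$ be independent standard logistic variables, and let $L=2^n$. Any measure $\phi_u$ dominates, on its unfrozen edges, the percolation $\{e:u_e+\zeta_e\ge\frac12\log q\}$. For $x\in\Z^2\cap\La_{L/10}$, let $\tau_x$ be the least $t$ such that $\{e:t+X_{\le n}(e)+\zeta_e\ge0\}\in\Circ(x;1.3L,1.7L)$. Let $\bar\tau$ be the average of the $\tau_x$. At $t=0$ this percolation is self-dual, invariant and positively associated. So $\bP(\bar\tau\le0)\ge c$ by (RSW).

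The gradient of $-\bar\tau$ in $\zeta$ is a probability vector. The Poincar\'e inequality for the logistic law gives $\E\Var(\bar\tau\mid X)\le C$. Next apply Lemma \ref{lem:tal} to $\E[\bar\tau\mid X]$, as in Step (4) above. For layer $n-i$ we have $S_2\le C\sigma^2$ and $S_1\le C\sigma^24^{-i}$, and we take $T=i$. This yields
\[
\Var\bar\tau\le C(1+\sigma^2\log n)\le C(1+\sigma^2J_1).
\]
Hence, with probability at least $1-\delta$, some $\tau_x$ is at most $C(1+\sigma M^{2/3})$. This is less than $M\sigma_n-\frac12\log q$, because $\sigma_n\ge\sigma/2$.
\end{proof}

Suppose that Theorem \ref{thm:good} is false. Let $m$ be minimal such that $(m-3J,m]\subset[K,\infty)$ contains no good scale. By Lemma \ref{lem:base}, Assumption (A) holds. For the rest of this section we use the units of Section \ref{sec:sharp} and derive a contradiction.

\subsection{Coexistence of two phases}

\begin{lemma}\label{lem:coex}
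Let $n\in(m-3J,m]$, $L=2^n$ and $H=\La_{2^{n-J_1}}$. Then
\begin{align}
\E\,\phi^1_{\La_{6L},\,-M/2+X_{\le n}}\big(\Circ(1.2L,1.8L)\big)&\ge1-\eps,\label{e:plus}\\
\E\,\phi^0_{\La_{4L},\,M/2+X_{\le n}}\big(\Circ(L,2L)\big)&\le\eps,\label{e:minus}\\
\E\,\phi^{0,H}_{\La_{4L},\,2M/5+X_{\le n}}\big(\Circ^*(L,2L)\big)&\ge1-2\eps.\label{e:hole}
\end{align}
\end{lemma}

\begin{proof}
Put $u=-M+X_{\le n}$. Since $n$ is not good, duality shows that $\omega^1_{\La_{16L}}(u)$ has an open path of diameter $L/2$ in $\La_{3L}$ with probability at least $\delta$. The process $e\mapsto\omega^1_{\La_{10L}(e)}(u)_e$ is invariant and positively associated. On $\La_{3L}$ it lies between $\omega^1_{\La_{16L}}(u)$ and $\omega^1_{\La_{7L}}(u)$. By (RSW), the latter lies in $\Circ(1.4L,1.6L)$ with probability at least $c$. Proposition \ref{prop:sharp}, with $w=L/10$, gives \eqref{e:plus}.

The dual of \eqref{e:plus}, centred at $(3L/2,0)$, provides a dual path from $\La_L$ to $\La_{2L}^c$. This gives \eqref{e:minus}.

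For \eqref{e:hole}, apply Lemma \ref{lem:piv} to the frame and event of \eqref{e:plus}, with $k=n-J_1$. Average over $z\in2^k\Z^2\cap\La_{L/5}$. For some such $z$,
\[
\iota_k(z)\le C\Gamma4^{M-J_1}+6M\,100^{-J}+e^{-10K}\le\eps .
\]
So $\E I_k(z,t)\le\eps$ for some $t\in[-M/2,-2M/5]$. At level $-2M/5$, the event in \eqref{e:plus} therefore has probability at least $1-2\eps$ even when $\La_{2^k}(z)$ is frozen closed. This event implies $\Circ(z;L,2L)$, and $\La_{4L}(z)\subset\La_{6L}$. Translate by $-z$ and dualize.
\end{proof}

Now fix
\[
k=m-2J,\qquad\rho=2^{k-2},\qquad H=\La_{2\rho},\qquad R=2^m .
\]
The next lemma finds the range $\ell$ of influence of a wired box of size comparable to $\rho$. Beyond this range the free phase screens the box. At this range, boundedly many such boxes create a circuit.

\begin{lemma}\label{lem:range}
There is $n_*\in[k+10,k+J_1)$ such that, with $\ell=2^{n_*}$, the following hold.
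\begin{enumerate}
\item Put $t_n=M/10$ for $n<k+J_1$, and $t_n=2M/5$ otherwise. For $n\in(n_*,m]$ and $L=2^n$,
\[
\E\,\phi^{0,H}_{\La_{4L},\,t_n+X_{\le n}}\big(\Circ^*(L,2L)\big)\ge1-2\eps .
\]
\item There is a set $\Xi\subset\Z^2\cap\La_{8\ell}$ of at most $C_1$ points, where $C_1\ge1$ is absolute, such that, with $H'=\bigcup_{z\in\Xi}\La_\rho(z)$,
\[
\E\,\phi^{0,H'}_{\La_{16\ell},\,M/4+X_{\le n_*}}\big(\Circ(\ell,2\ell)\big)\ge1-\eps .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Given $n$ and $x\in\Z^2$, let $\omega^x$ be the configuration with field $M/8+X_{\le n}$, frozen closed outside $\La_{5L}(x)$ and open on $\La_{2^k}(x)$. Let $n_*$ be the largest $n\in(k+10,k+J_1)$ for which
\begin{equation}\label{e:tent}
\bP\big(\omega^0\in\Circ^*(1.4L,1.6L)\big)<1/2 .
\end{equation}
If there is none, let $n_*=k+10$. For $n_*<n<k+J_1$, item (1) follows from the dual of Proposition \ref{prop:sharp} with $w=2^{k-1}$. For larger $n$ it follows from \eqref{e:hole}.

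If $n_*=k+10$, item (2) is obtained by covering $\La_{2\ell}$ with boxes $\La_\rho(z)$. Otherwise take $n=n_*$. Let $\Pi$ be an independent Bernoulli subset of $\Z^2$ with density $\ell^{-2}$. The process $\max_{x\in\Pi}\omega^x$ is invariant and positively associated. By \eqref{e:tent}, it has an open path of diameter $\ell/10$ in $\La_{3\ell}$ with probability at least $c$. By (RSW), it lies in $\Circ(1.4\ell,1.6\ell)$ with probability at least $c'$.

Only the points of $\Pi\cap\La_{7\ell}$ matter for this event. Except with probability $c'/2$, there are at most $C$ of them. So there is a deterministic set $\Pi_0\subset\La_{7\ell}$ of at most $C$ points such that $\max_{x\in\Pi_0}\omega^x$ has the circuit with probability at least $c'/2$. This configuration lies below the one with all the boxes $\La_{2^k}(x)$, $x\in\Pi_0$, frozen open and with $\La_{12\ell}^c$ frozen closed. Apply Proposition \ref{prop:sharp} with $\sO=\bigcup_{x\in\Pi_0}\La_{2^k}(x)$, $\sC=\La_{13\ell}^c$ and $w=2^k$. Then cover $\sO^w$ with boundedly many boxes $\La_\rho(z)$.
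\end{proof}

Define the \emph{local cost}
\[
\mathsf c(z)=-\log\phi^0_{\La_{4\ell}(z),\,M/4+X_{\le n_*}}\big(\Circ(z;\rho,2\rho)\big).
\]
Put $\eta=\delta/(2C_1)$, and choose $\lambda$ such that
\[
\bP(\mathsf c(0)>\lambda)\le\eta\le\bP(\mathsf c(0)\ge\lambda).
\]
By \eqref{e:sup} and $J=o(M^2/\log M)$, the event
\[
\mathcal B_z=\big\{|X_{(n,m]}|\le M/100\text{ on }\La_{2^{n+2}}(z)\text{ for all }n\in[k-2,m)\big\}
\]
has probability $1-o(1)$. On $\mathcal B_0$, apply \eqref{e:chain} successively at the scales $n_*,n_*-1,\dots,k-1$, using the dual of \eqref{e:plus}. Then use \eqref{e:minus} at scale $k-2$. This gives $\E[e^{-\mathsf c(0)}\mathbf 1_{\mathcal B_0}]\le3J\eps=o(1)$, and hence $\lambda\ge10$. We shall need no upper bound on $\lambda$.

\subsection{The surface term}
We build a circuit at scale $R$ along a nodal line of the coarse layers. Such a line visits only a small fraction of the boxes. Put $k_1=n_*+b$ and $Y=X_{(k_1,m]}$, and note that $J\le m-k_1\le2J$.

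\begin{lemma}\label{lem:nodal}
With probability at least $c$, there is a closed curve around the origin in $\La_{1.9R}\setminus\La_{1.1R}$ with two properties. It meets at most $4^{m-k_1}e^{-cJ/b}$ of the boxes $\La_{2^{k_1}}(y)$, $y\in2^{k_1}\Z^2$. Also, $Y\ge-M/100$ on its $2^{k_1+2}$-neighbourhood.
\end{lemma}

\begin{proof}
Declare $e$ open if $Y(e)\ge0$. The events $\Circ(1.1R,1.2R)$ and $\Circ^*(1.8R,1.9R)$ are independent. By (RSW), both occur with probability at least $c$. In that case take the outer boundary loop of the cluster of the open circuit. This loop crosses no open or dual-open edge, and stays within distance $1$ of an open edge.

By \eqref{e:grad}, with probability $1-o(1)$,
\begin{equation}\label{e:gradall}
|\nabla X_{(i,m]}|\le M^{0.9}2^{-i}\quad\text{on }\La_{3R},\text{ for all }i\in[k_1,m).
\end{equation}
This gives the second property.

Fix $y\in\La_{2R}$. For $i\in\{k_1+2b,k_1+4b,\dots\}$ with $i<m$, let $E_i$ be the following event. First, $|X_{(i,m]}(y)|\ge1$. Second, the percolation $\{X_{(k_1,i]}\ge0\}$ lies in $\Circ(y;2^{i-b},2^{i-b+1})$ if $X_{(i,m]}(y)>0$, and in the dual event otherwise. Under \eqref{e:gradall}, $E_i$ forces $X_{(i,m]}$ to have constant sign on $\La_{2^{i-b+1}}(y)$. So $Y$ has an open or a dual circuit there, and the loop avoids $\La_{2^{k_1}}(y)$.

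Condition on the noise outside $\La_{2^{i+1}}(y)\times[1,2^{i+1})$. This determines $X_{(i+1,m]}(y)$ and all the events $E_{i'}$ with $i'>i$. The variable $X_{i+1}(y)$, and the field $X_{(k_1,i]}$ on $\La_{2^{i-b+1}}(y)$, remain independent with their original laws. By (RSW), $E_i$ has conditional probability at least $c$. Thus no $E_i$ occurs with probability at most $e^{-cJ/b}$. Markov's inequality gives the first property, except with probability $o(1)$.
\end{proof}

\begin{lemma}\label{lem:surface}
The event
\[
\mathcal R=\Big\{-\log\phi^0_{\La_{2R}\setminus\La_R,\,M/3+X_{\le m}}\big(\Circ(R,2R)\big)\le C\lambda\,4^{m-n_*}e^{-cJ/b}\Big\}
\]
has probability at least $c$.
\end{lemma}

\begin{proof}
Call $y\in\ell\Z^2$ favourable if
\[
\phi^0_{\La_{16\ell}(y),\,M/4+X_{\le n_*}}\big(\Circ(y;\ell,2\ell)\big)\ge\tfrac12e^{-C_1\lambda}.
\]
Suppose that $\mathsf c(z)\le\lambda$ for all $z\in y+\Xi$. By the FKG inequality, the events $\Circ(z;\rho,2\rho)$ then occur together with probability at least $e^{-C_1\lambda}$. By Lemma \ref{lem:fill}, with $r=4\rho$, and Lemma \ref{lem:range}(2), the site $y$ is favourable with probability at least $1-C_1\eta-2\eps\ge1-\delta$.

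By (P), with probability $1-o(1)$ every box $\La_{2^{k_1}}(y)$, $y\in2^{k_1}\Z^2\cap\La_{2R}$, is surrounded by a circuit of favourable sites within $\La_{1.6\cdot2^{k_1}}(y)$. By \eqref{e:sup}, with probability $1-o(1)$ we also have $|X_{(n_*,k_1]}|\le M/100$ on $\La_{2R}$.

Take the curve of Lemma \ref{lem:nodal}, and collect the favourable sites on the circuits around the boxes that it meets. There are at most $C4^{m-n_*}e^{-cJ/b}$ of them. For each such site $y$, the box $\La_{16\ell}(y)$ lies in the annulus, and $M/3+X_{\le m}\ge M/4+X_{\le n_*}$ on it. By gluing, the events $\Circ(y;\ell,2\ell)$ together imply $\Circ(R,2R)$. The FKG inequality concludes the proof.
\end{proof}

\subsection{The bulk term and the contradiction}

\begin{proof}[Proof of Theorem \ref{thm:good}]
Let $\La=\La_{3R}$. Let $\varrho(\omega)$ be $q$ to the power minus the number of clusters touching the boundary of $\La$. Then $\varrho$ is increasing, and $\phi^1_{\La,v}$ has density proportional to $\varrho$ with respect to $\phi^0_{\La,v}$. Put
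\[
G(v)=\log\phi^0_{\La,v}(\varrho).
\]
Up to a constant, this is the difference between the wired and free log partition functions. It is increasing in $v$. For a box $B\subset\La$ and an event $E$ depending on the edges of $B$,
\begin{equation}\label{e:G}
G(v^B)+\log\phi^0_{\La,v}(\text{an open circuit surrounds }B)\ \le\ G(v)\ \le\ G(v^B)-\log\frac{\phi^1_{\La,v}(E)}{\phi^0_{\La,v}(E)} .
\end{equation}
The first inequality is Lemma \ref{lem:fill} for $F=\varrho$. The second says that $\phi^0_{\La,v}(\varrho\mid E)\le\phi^0_{\La,v^B}(\varrho)$.

For $t\in[0,1]$, let $u_t=t+X_{\le m}$ on $\La_R$, and $u_t=M/3+X_{\le m}$ elsewhere.

\textbf{Step (1): upper bound.} We have $G(u_1)\le G(u_0^{\La_R})$. So \eqref{e:G} gives, on $\mathcal R$,
\begin{equation}\label{e:upper}
G(u_1)-G(u_0)\le C\lambda\,4^{m-n_*}e^{-cJ/b}.
\end{equation}

\textbf{Step (2): the gain at one point.} Fix $t\in[0,1]$ and $z\in\ell\Z^2\cap\La_{R/4}$. Write $u=u_t$, $B=\La_{2\rho}(z)$, $E=\Circ(z;\rho,2\rho)$ and $h=h_{k-1,z}$. On $\mathcal B_z$, for each $n\in[k-2,m]$,
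\[
-M/2+X_{\le n}\le u\le t_n+X_{\le n}\quad\text{on }\La_{2^{n+2}}(z),
\]
with $t_n$ as in Lemma \ref{lem:range}. Indeed, these boxes lie in $\La_R$ when $n\le m-3$, and $t_n=2M/5$ for the remaining $n$. We claim that, with probability $1-o(1)$,
\begin{equation}\label{e:three}
\phi^1_{\La,u}(E)\ge\tfrac12,\qquad
\phi^{0,B}_{\La,u}\big(\Circ^*(z;2\ell,4\ell)\big)\ge\tfrac12,\qquad
\phi^0_{\La,u+4Mh}\big(\Circ(z;2\rho,4\rho)\big)\ge\tfrac12 .
\end{equation}
For the first bound, note that $\La\subset\La_{4R}(z)$. Apply \eqref{e:chain} and \eqref{e:plus} successively at the scales $m,m-1,\dots,k-2$. On $\mathcal B_z$, the quenched probability of failure is at most a sum of fewer than $3J$ terms, each of mean at most $\eps$. Markov's inequality then applies. The second bound follows in the same way from Lemma \ref{lem:range}(1), at the scales $m,\dots,n_*+1$. The third is Lemma \ref{lem:force} at scale $k-1$, since $u+4Mh\ge3M+X_{\le k-1}$ on $\La_{4\rho}(z)$.

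The event $E$ depends only on the edges of $B$. So the second bound in \eqref{e:three} gives $\phi^0_{\La,u}(\Circ^*(z;2\ell,4\ell)\mid E)\ge1/2$. By \eqref{e:chain}, and since $u\le M/4+X_{\le n_*}$ on $\La_{4\ell}(z)$,
\[
\tfrac12\,\phi^0_{\La,u}(E)\le\phi^0_{\La,u}\big(E\cap\Circ^*(z;2\ell,4\ell)\big)\le\phi^0_{\La_{4\ell}(z),u}(E)\le e^{-\mathsf c(z)} .
\]
Use the first inequality of \eqref{e:G} for $v=u+4Mh$, and the second for $v=u$. With \eqref{e:three}, we obtain
\[
G(u+4Mh)\ge G(u^B)-\log2\ge G(u)+\mathsf c(z)-3\log2 .
\]
The cost $\mathsf c(z)$ is independent of $\mathcal R$, as they use disjoint parts of the noise. Recalling that $\lambda\ge10$, we conclude that the event
\[
\mathcal R\cap\{|Z_{k-1,z}|\le4\sqrt J\}\cap\{G(u+4Mh)-G(u)\ge\lambda/2\}
\]
has probability at least $c\eta-o(1)\ge c'$.

\textbf{Step (3): lower bound.} Write $G(u+4Mh)-G(u)$ as the integral over $s\in[0,4M]$ of the nonnegative derivative $\sum_eh(e)\,\partial_eG(u+sh)$. The function $h$ is supported in $\La_{R/2}$, so the shift does not affect $\mathcal R$. Step (2) and \eqref{e:CM} give
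\[
\E\Big[\mathbf 1_{\mathcal R}\sum_eh_{k-1,z}(e)\,\partial_eG(u_t)\Big]\ge\lambda/\Gamma .
\]
There are at least $c4^{m-n_*}$ points $z$, and $\sum_zh_{k-1,z}\le C4^M\mathbf 1_{\La_R}$. Summing over $z$ and integrating over $t\in[0,1]$, we find
\[
\E\big[\mathbf 1_{\mathcal R}\big(G(u_1)-G(u_0)\big)\big]\ge\lambda\,4^{m-n_*}e^{-CM^{5/4}} .
\]
Compare this with \eqref{e:upper}. The factor $\lambda4^{m-n_*}$ cancels, and we are left with
\[
e^{-CM^{5/4}}\le Ce^{-cM^{3/2}/\log M}.
\]
This is false for large $M$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:main}

Fix $M$ as in Theorem \ref{thm:good} and put $a_0=1/(3MK)$. We return to the original units, and constants may now depend on $q,\sigma,a,M$. For a good scale $k$ and $r=2^k$, call $y\in r\Z^2$ \emph{primal-favourable} if
\[
\omega^0_{\La_{16r}(y)}(M\sigma_k+X_{\le k})\in\Circ(y;r,2r).
\]
Call it \emph{dual-favourable} if $\omega^1_{\La_{16r}(y)}(-M\sigma_k+X_{\le k})\in\Circ^*(y;r,2r)$. Both families satisfy (P), and both are independent of $X_{>k}$.

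\subsection{Crossing probabilities}

\begin{proof}[Proof of Theorem \ref{thm1}]
Put $s=tN^{a/2}$. By duality, rotation invariance and monotonicity in the boundary conditions, it suffices to prove that $p_N^0(-t)\ge ce^{-Cs^2}$ and that
\begin{equation}\label{e:path}
\E\,\phi^1_{\La_{4N},\,-t+X}\big(\La_{3N}\text{ contains an open path of diameter at least }N\big)\le Ce^{-cs^2}.
\end{equation}

\textbf{Step (1): the lower bound.} We may assume that $N$ is large. Choose a good scale $k$ with $N/2^k$ between two large constants. By (P), with probability at least $1/2$ the primal-favourable sites cross $[-3N,3N]\times[-N/2,N/2]$ lengthwise. Next, $X_{>k}\ge-C\sigma_k$ on $\La_{4N}$ with probability at least $1/2$. Add a multiple of a bump, in a layer $n$ with $2^n\in[4N,8N]$, that raises the field by $t+C\sigma_k$ on $\La_{4N}$. Its Cameron--Martin norm is at most $C(1+s)$. Hence
\[
\bP\big(X_{>k}\ge t+M\sigma_k\text{ on }\La_{4N}\big)\ge ce^{-Cs^2}.
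\]
The two events are independent, and together they produce the crossing by gluing.

\textbf{Step (2): the upper bound.} We use a capacity estimate, as in \cite{MS24}. We may assume that $s$ is large. Since $N\ge s^{2/a}$, there is a good scale $k$ with $cN/s^3\le2^k\le N/s^3$. Then $\sigma_k\le CN^{-a/2}s^{3a/2}\le Cts^{-1/2}$, so $M\sigma_k\le t/2$.

By (P), except with probability $Cs^6e^{-s^2}$, every curve in $\La_{3N}$ of diameter at least $4N/s$ meets $\La_{2^k}(y)$ for some dual-favourable $y$. An open path of this diameter can do so only if $X_{>k}\ge t/2$ somewhere in $\La_{16\cdot2^k}(y)$.

Apply this to $j=\lfloor s/100\rfloor$ well-separated pieces of the path in \eqref{e:path}. We obtain boxes $B_i=\La_{20N/s}(x_i)$, $1\le i\le j$, with $x_i\in(N/s)\Z^2\cap\La_{4N}$, such that
\[
\operatorname{dist}(B_i,B_{i'})\ge|i-i'|N/s,\qquad F:=\frac1j\sum_{i=1}^j\sup_{B_i}X_{>k}\ge t/2 .
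\]
There are at most $(Cs^2)^j$ choices of boxes. For a fixed choice, $\E F\le C\sigma_k\sqrt{\log s}\le t/4$. Moreover, $F$ is a supremum of Gaussian variables with variance at most
\[
\frac{C\sigma_k^2}{j}+\frac{C}{j^2}\sum_{i\ne i'}\big(|i-i'|N/s\big)^{-a}\le CN^{-a}.
\]
By the Borell--TIS inequality, $\bP(F\ge t/2)\le e^{-cs^2}$. A union bound gives \eqref{e:path}.

The estimates on $\xi_\pm$ follow at once. The relevant probabilities are at least $ce^{-C}$ when $s\le1$, and tend to zero uniformly as $s\to\infty$.
\end{proof}

\subsection{Correlations and magnetization}

\begin{lemma}\label{lem:arm}
If $0\le t\le N^{-a/2}$, then $\E\,\phi^1_{\La_N,t+X}(0\leftrightarrow\partial\La_N)\le CN^{-c}$.
\end{lemma}

\begin{proof}
Choose good scales $k_1<k_2<\cdots$ with gaps in $[D,D+3J]$, where $D\ge12$ is fixed below. Put $r_l=2^{k_l}$ and $\vartheta=2^{-aD/2}$. Let $F_l$ be the event that the dual-favourable sites of scale $k_l$ form a circuit around the origin in $\La_{320r_l}\setminus\La_{280r_l}$. Define
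\[
U_l=\sigma_{k_l}^{-1}\sup_{\La_{400r_l}}X_{(k_l,k_{l+1}]},\qquad T_l=\sum_{l'>l}\vartheta^{\,l'-l}U_{l'}^+ .
\]
All the $F_l$ and $U_l$ are independent, because they use disjoint parts of the noise and of the attempts. We have $\bP(F_l)\ge1/2$. Uniformly in $l$ and $D$, we also have $\E e^{U_l^+}\le C$ and $\bP(U_l\le-M-1-1/\sigma)\ge p>0$. The last bound follows by subtracting a multiple of a bump in layer $k_l+9$.

Let $j$ be the number of $l$ with $400r_l\le N$. For such $l$ we have $t\le\sigma_{k_l}/\sigma$. If $U_l\le-M-1-1/\sigma$ and $T_l\le1$, then $t+X_{>k_l}\le-M\sigma_{k_l}$ on $\La_{400r_l}$. If $F_l$ also occurs, a dual circuit separates $0$ from $\partial\La_N$.

Except with probability $e^{-cj}$, at least $pj/4$ indices $l\le j$ satisfy both $F_l$ and the condition on $U_l$. If $\vartheta\le1/2$, then $\sum_{l\le j}T_l$ is a combination of the $U_{l'}^+$ with coefficients at most $1$ and total weight at most $2\vartheta j$. By Jensen's and Markov's inequalities,
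\[
\bP\Big(\sum_{l\le j}T_l\ge pj/4\Big)\le C^{2\vartheta j}e^{-pj/4}.
\]
For $D$ large this is at most $e^{-pj/8}$. Since $j\ge c\log N-C$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The infinite-volume measures are dominated by the wired measure in any box. So the two-point function at level $-t$ is at most $Ce^{-ct^2|x|^a}$ by \eqref{e:path}, and at most $C|x|^{-c}$ by Lemma \ref{lem:arm}. Take the geometric mean of these two bounds. The upper bound on $\E\phi^\bullet_{t+X}(0\leftrightarrow\infty)$ is Lemma \ref{lem:arm} with $N=\lfloor t^{-2/a}\rfloor$, or with $N\to\infty$ if $t=0$.

For the lower bounds, note that the averaged measures are positively associated, and dominate the averaged free measure in any box. A connection from $0$ to $x$ is implied by boundedly many long-way crossings of $2{:}1$ rectangles at each dyadic scale $N\le C|x|$. By Theorem \ref{thm1}, its probability is at least
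\[
\prod_{2^i\le C|x|}c\,e^{-Ct^22^{ia}}\ge c\,|x|^{-C}e^{-Ct^2|x|^a}.
\]
In the same way, crossings at all dyadic scales connect $0$ to infinity at level $t>0$. The scales below $Ct^{-2/a}$ contribute a factor at least $ct^C$. The remaining scales contribute $\prod_i\big(1-Ce^{-ct^22^{ia}}\big)^C\ge c$.
\end{proof}

\appendix
\section{A variance inequality}\label{app}

The following is a version of Talagrand's inequality \cite{Tal94}. Its proof combines the semigroup argument of \cite{CEL12} with the monotone rearrangement of \cite{BKKKL}.

\begin{lemma}\label{lem:tal}
Let $(\gamma_Q)$ be finitely many standard Gaussian vectors, and let $(y_z)$ be finitely many random elements of standard Borel spaces, all independent. Let $f=f(\gamma,y)\in[0,1]$ be Lipschitz in $\gamma$. Suppose that $f_z^-\le f\le f_z^+$ almost surely, where $f_z^\pm$ do not depend on $y_z$, and put $o_z=\E[f_z^+-f_z^-]$.

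Divide the indices $Q$ into groups. For each group, put $S_p=\sum_Q\|\nabla_Qf\|_{L^p}^2$ for $p=1,2$. Regard the $y_z$ as one more group, with $S_2=\sum_zo_z$ and $S_1=\sum_zo_z^2$. Then, for any choice of a number $T\ge0$ for each group,
\[
\Var f\le C\sum_{\mathrm{groups}}\frac{S_2+e^TS_1}{1+T}.
\]
If there are no variables $y_z$, then $f$ need not be bounded.
\end{lemma}

\begin{proof}
We may take each $y_z$ uniform on $[0,1]$. Replace $f$ by its increasing rearrangement in one variable $y_z$. This operation preserves the law and the order of functions, and contracts $L^1$ and $L^2$ distances on each fibre.

Applying the contraction to difference quotients, and averaging over directions, shows that $\|\nabla_Qf\|_{L^1}$ and $\|\nabla_Qf\|_{L^2}$ do not increase. Rearranging the bounds $f_{z'}^\pm$ along with $f$ preserves the hypothesis and the numbers $o_{z'}$. Monotonicity in the other variables is also preserved. So we may assume that $f$ is increasing in every $y_z$.

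Write $y_z$ in binary digits. Let $D_{z,d}f$ be half the difference between the values of $f$ for the two choices of the $d$-th digit. By monotonicity,
\[
\|D_{z,d}f\|_{L^2}^2\le\|D_{z,d}f\|_{L^1}\le2^{-d}o_z .
\]
Let $P_t$ be the product of the Ornstein--Uhlenbeck semigroup and the Bonami--Beckner semigroup on the digits. Let $v$ range over the functions $|\nabla_Qf|$ and $|D_{z,d}f|$. The commutation relations and hypercontractivity give
\[
\Var f\le2\int_0^\infty e^{-2t}\sum_v\|P_tv\|_{L^2}^2\,\dd t,\qquad
\|P_tv\|_{L^2}\le\|v\|_{L^{1+e^{-2t}}}\le\|v\|_{L^2}^{1-\theta}\|v\|_{L^1}^{\theta},
\]
where $\theta=\tanh t$. By H\"older's inequality, the sum over one group is at most
\[
S_2^{1-\theta}S_1^\theta\le e^{-\theta T}\big(S_2+e^TS_1\big).
\]
It remains to integrate over $t$.
\end{proof}

\end{document}
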